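\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ronk}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bO}{\overline{\Omega}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}
\title{Limit shapes with polygonal boundary are algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}

Kenyon and Okounkov \cite{KO} showed that the curved part of the limit shape of a periodic dimer model is encoded by an analytic plane curve $Q$. They stated that $Q$ is algebraic whenever the boundary contour is a polygon with sides in coordinate directions. They proved this for lozenge tilings, when the contour is connected and its sides cycle through the three directions.

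Here we prove it for every spectral curve, every value of the volume constraint, any number of boundary components, and any order of the sides. We also find the Newton polygon of $Q$. It is a multiple of the Newton polygon of the spectral curve, and for nondegenerate contours the multiple is read off from the corners and the Euler characteristic of the domain. The proof works directly with the variational problem. In particular, it gives the continuity at the frozen boundary asked for in \cite[Section 2.4]{KO}.

\subsection{Variational principle}

Let $P(z,w)=0$ be the spectral curve of a periodic dimer model. Let $\Delta$ be its Newton polygon, which we assume has nonempty interior $\Delta^\circ$. Denote the sides of $\Delta$ by $e_i$, their primitive outer normals by $v_i$, and put
$$
H(x)=\max_{p\in\Delta}p\cdot x\,,\qquad J(s,t)=(-t,s)\,.
$$
The surface tension $\sigma$ is the Legendre transform of the Ronkin function $\Ronk$ of $P$. It is convex and continuous on $\Delta$. The curve $P$ is a Harnack curve, and we use the following known consequences, see \cite{KOS,KOH,MR,PR}. Here $\cA$ is the interior of the amoeba of $P$.

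\begin{itemize}
\item[(H1)] $\Ronk$ is convex and $C^1$. Its gradient is integral outside $\cA$. It maps $\cA$ diffeomorphically onto $\Delta^*=\Delta^\circ\setminus G$, where $G\subset\Z^2$ is the set of \emph{gaseous slopes} and $|G|$ is the genus of $P$. On $\Delta^*$ the function $\sigma$ is analytic and $\det D^2\sigma=\pi^2$.
\item[(H2)] For a suitable choice of the signs of $z$ and $w$, the points of $P$ over $\cA$ are $\exp(\nabla\sigma(q)\pm i\pi Jq)$, $q\in\Delta^*$. They are smooth unless $q\in\Z^2$. The points over $\partial\cA$ are smooth and real.
\item[(H3)] $\Ronk-H$ is bounded, and $\cA$ lies within bounded distance of the union of the rays $\R_{\ge0}v_i$.
\end{itemize}

By (H1), $\sigma$ is strictly convex in $\Delta^\circ$ and has no subgradient at a nonintegral point of $\partial\Delta$. At such a point its derivative in any direction into $\Delta^\circ$ is therefore $-\infty$. By (H3) and convexity, $\xi\cdot\nabla\Ronk(\xi)\ge H(\xi)-O(1)$. Hence $\nabla\Ronk(\xi)$ approaches $e_i$ as $\xi\to\infty$ within bounded distance of $\R_{\ge0}v_i$.

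Let $\Omega\subset\R^2$ be a bounded connected domain, and let the contour $C\subset\R^3$ be the graph of a continuous function on $\partial\Omega$. A Lipschitz function with these boundary values and with gradient in $\Delta$ is called \emph{admissible}. The contour is \emph{feasible} if such a function exists. The \emph{limit shape} $h$ is the admissible function minimizing
$$
\cE(h)=\int_\Omega\big(\sigma(\nabla h)+c\,h\big)\,dx\,,\qquad x=(x_1,x_2)\,,
$$
where $c\in\R$ is the Lagrange multiplier of the volume constraint.

\subsection{Complex Burgers equation}

The \emph{liquid region} $L\subset\Omega$ is the open set of points near which $h$ is $C^1$ with gradient in $\Delta^*$. There $h$ is analytic, and the field $\xi=\nabla\sigma(\nabla h)$ satisfies $\dv\xi=c$. On $L$ set
$$
(z,w)=\exp(\xi+i\pi J\nabla h)\,,\qquad (\zeta,\omega)=(e^{-cx_1}z,\,e^{-cx_2}w)\,.
$$
Then $P(z,w)=0$, and the Euler--Lagrange equation becomes the complex Burgers equation of \cite{KO}. For $c\ne0$ it says that $(\zeta,\omega)$ lies, locally, on an analytic curve $Q=0$. For $c=0$ it says that
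$$
Q_0=x_1zP_z+x_2wP_w
$$
depends analytically on $(z,w)$. In both cases $L$ acquires a complex structure, which we recall in Section \ref{s_cx}.

\subsection{Polygonal contours}

We call $C$ \emph{polygonal} if $\partial\Omega$ is a finite union of disjoint simple closed polygons and $C$ consists of finitely many segments, each parallel to one of the vectors $(v_i,H(v_i))$. For $P=z+w-1$ these are the coordinate directions of \cite{KO}. We label the corresponding side of $\Omega$ by $v_i$ and orient it along $v_i$.

A vertex is \emph{extremal} if its two sides both point towards it or both point away from it. Let $2m$ be the number of extremal vertices, and let $r$ be the number of those at which the angle of $\Omega$ exceeds $\pi$.

A \emph{taut path} is a broken line $\gamma\subset\bO$ with links in the directions $v_i$, which meets $\Omega$ and joins two points of $\partial\Omega$ whose heights differ by $\int H(\dot\gamma)$. All admissible functions agree on such a path. So there are no taut paths if the contour does not force the height at any interior point.

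\subsection{Algebraic solutions}

\begin{Theorem}\label{t1}
For any spectral curve $P$, any $c\in\R$, and any feasible polygonal contour, the following hold.
\begin{itemize}
\item[\textup{(i)}] The map $\nabla h:L\to\Delta^*$ is proper, of degree $-d\le0$, and $L$ has at most $d$ components.
\item[\textup{(ii)}] Up to finitely many points, $L$ is one half of a compact real Riemann surface $X$ whose components are $M$-curves, and $\zeta,\omega$ are meromorphic on $X$. If $c\neq0$, the image of $X$, counted with multiplicity, is a real algebraic curve $Q(\zeta,\omega)=0$ with Newton polygon $d\Delta$. If $c=0$, then $X$ is a branched cover of $P$ of degree $d$ and $Q_0$ is meromorphic on $X$.
\item[\textup{(iii)}] The set $L$ and the functions $z,w$ are semialgebraic in the coordinates $(e^{cx_1},e^{cx_2})$, or $(x_1,x_2)$ if $c=0$. Thus in these coordinates the frozen boundary $\partial L$ lies on an algebraic curve. At every point of $\partial L$, the functions $z,w$ have limits in $\R\cup\infty$ along each local component of $L$.
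\item[\textup{(iv)}] On $\Omega\setminus\overline L$ the function $h$ is piecewise linear, with finitely many pieces and integral slopes.
\end{itemize}
\end{Theorem}

\begin{Theorem}\label{t2}
One always has $d\le m-\chi(\Omega)$. If there are no taut paths, then $d\ge m-\chi(\Omega)-r$.
\end{Theorem}

Call $C$ \emph{cyclic} if, along each component of $\partial\Omega$ traversed with $\Omega$ on the left, the labels run through the $v_i$ in clockwise order.

\begin{Corollary}\label{c1}
If $C$ is cyclic and has no taut paths, then $d$ equals the number of sides carrying any given label. If $\Omega$ is simply connected and $P$ has genus zero then, whether or not $C$ is cyclic, every component of $X$ has genus zero.
\end{Corollary}

For $P=z+w-1$ and a connected contour, these are the degree and the genus in \cite[Theorem 2]{KO}. We do not assert that $Q$ is irreducible.

\subsection{Earlier work}

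The closest result is due to Astala, Duse, Prause and Zhong \cite{ADPZ}. They treat general dimer models with $c=0$ in a class of simply connected polygons, called natural there, in which the order of the sides is restricted. They prove that frozen boundaries are algebraic, and they classify their singularities, which we do not attempt. The idea of deducing algebraicity from properness and reflection is theirs, and goes back to \cite[Section 2.4]{KO}. Explicit solutions with periodic weights are known for the Aztec diamond, the hexagon and astroidal domains \cite{BB,BoBo,BBG}. Particular families of domains with holes are studied in \cite{BGG,Kuch}.

The regularity theory behind \cite{ADPZ} is that of De Silva and Savin \cite{DS}, which concerns $c=0$. We borrow from \cite{DS} the use of smooth approximations and length--area estimates, and Lemma \ref{l_edge} is a relative of their Theorem 1.3. Our main estimate has a different source. A solution with polygonal boundary is tangent to the translates of the Wulff shape at a bounded number of points, by a count of saddles in the tradition of Rad\'o, see \cite{HMW}. This gives an energy bound that holds up to $\partial\Omega$, for any $c$ and any topology.

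\section{Regularity}

\subsection{Uniqueness}

Since $\sigma$ is not strictly convex on $\partial\Delta$, we first check that the minimizer is unique. Let $h,h'$ be minimizers and $E=\{\nabla h\ne\nabla h'\}$. Almost everywhere on $E$ the two gradients lie on a common side of $\Delta$. So for generic $t\in(0,1)$, the gradient of the minimizer $h_t=(1-t)h+th'$ is a nonintegral point of $\partial\Delta$ almost everywhere on $E$.

If $g$ is admissible, then $E\cap\{\nabla g\in\Delta^\circ\}$ is a null set. Otherwise, by monotone convergence, the derivative of $\cE$ at $h_t$ towards $g$ would be $-\infty$. Fix $q\in\Delta^\circ$ and take for $g$ the median of $h$, $h'$ and $q\cdot x+a$, for all rational $a$. We find that $E\cap\{h\ne h'\}$ is null. Hence $E$ is null and $h=h'$.

\subsection{Smooth approximation}

Let $\Ronk_n=\Ronk*\rho_n+|\xi|^2/2n$, where $\rho_n$ is a radial mollifier of radius $1/n$, and let $\sigma_n$ be its Legendre transform. Each $\sigma_n$ is smooth on $\R^2$, with Hessian between two positive constants. We have $\sigma_n\le\sigma$ on $\Delta$ and $\sigma_n(p)\ge\frac n2\dist(p,\Delta)^2-O(1)$. Moreover $\Ronk_n\to\Ronk$ on $\cA$ and $\sigma_n\to\sigma$ on $\Delta^*$, locally uniformly with all derivatives.

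Let $h_n$ minimize $\cE_n(g)=\int(\sigma_n(\nabla g)+cg)$ over $h+W^{1,2}_0(\Omega)$. By uniformly elliptic theory \cite{LU}, $h_n$ is continuous on $\bO$, smooth in $\Omega$, and $C^1$ up to the open sides.

The $h_n$ are bounded in $W^{1,2}$. If $g$ is a weak limit and $\eta$ is a bounded measurable field, then
$$
\int\big(\eta\cdot\nabla g-\Ronk(\eta)+cg\big)\le\liminf\cE_n(h_n)\le\cE(h)\,.
$$
The supremum over $\eta$ shows that $g$ is an admissible minimizer, so $g=h$.

For $a\in\R^2$ define the \emph{Wulff shape} $W_a$, which also depends on $n$, by
$$
\nabla W_a(x)=\nabla\Ronk_n(a+cx/2)\,,\qquad W_a(0)=0\,.
$$
It is convex or concave, and it solves the same equation $\dv\nabla\sigma_n(\nabla W_a)=c$ as $h_n$. Hence $h_n-W_0$ satisfies the maximum and minimum principles. In the plane, such functions with bounded Dirichlet integrals are locally equicontinuous. Therefore $h_n\to h$ locally uniformly in $\Omega$.

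\begin{Lemma}\label{l_comp}
Let $V\subset\Omega$ be open and $\varphi\in C^2(\overline V)$. Suppose that $\nabla\varphi\in\Delta^*$ and $\dv\nabla\sigma(\nabla\varphi)<c$ on $\overline V$. Then $\max_{\overline V}(h-\varphi)$ is attained on $\partial V$.
\end{Lemma}

\begin{proof}
Otherwise $h_n-\varphi$ has a local maximum in $V$ for large $n$. At that point $c=\tr\big(D^2\sigma_n(\nabla\varphi)D^2h_n\big)\le\tr\big(D^2\sigma_n(\nabla\varphi)D^2\varphi\big)<c$.
\end{proof}

The substitution $(x,h,c)\mapsto(-x,-h,-c)$ preserves our class of problems. It turns statements about maxima into statements about minima, and we use it without further comment.

\subsection{Counting saddles}

Put $\xi_n=\nabla\sigma_n(\nabla h_n)$ and $\Psi_n=\xi_n-cx/2$. The matrix $D\Psi_n$ has trace zero, and
\begin{equation}\label{sym}
D^2\Ronk_n(\xi_n)\,D\Psi_n=D^2h_n-\tfrac c2D^2\Ronk_n(\xi_n)
\end{equation}
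is symmetric. Conjugation by $D^2\Ronk_n(\xi_n)^{1/2}$ thus makes $D\Psi_n$ symmetric and traceless, whence
\begin{equation}\label{qr}
|D\Psi_n|^2\le-2k\det D\Psi_n\,,
\end{equation}
where $k$ is the ratio of the larger eigenvalue of $D^2\Ronk_n(\xi_n)$ to the smaller. So $\Psi_n$ is quasiregular up to a reflection. Such a map is open or constant, and a bounded family with a common bound on $k$ is locally equicontinuous \cite{AIM}.

\begin{Lemma}\label{l_val}
If $\Omega$ has $s$ sides, a regular value of $\Psi_n$ has at most $4s$ preimages in $\Omega$.
\end{Lemma}

\begin{proof}
The preimages of $a$ are the critical points of $u=h_n-W_a$. The Hessian of $u$ at such a point is \eqref{sym}, so all of them are nondegenerate saddles. Take finitely many, and perturb $u$ near them so that their values become distinct and no new critical points appear.

On each side of $\Omega$, the function $u$ is convex or concave. Let $E$ consist of the vertices and one interior extremum of $u$ on each side that has one, so that $|E|\le2s$. Since $u$ has no local extrema in $\Omega$, every component of $\{u<t\}$ or of $\{u>t\}$ in $\bO$ meets $\partial\Omega$, and therefore meets $E$.

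Consider a saddle at level $t$. If its two descending sectors lie in one component of $\{u<t\}$, then a Jordan curve in $\{u\le t\}$ separates its two ascending sectors. So the saddle joins two components of $\{u<t\}$ or two components of $\{u>t\}$. As $t$ increases past a saddle of the first kind, the partition of $E$ by connectivity in $\{u<t\}$ becomes strictly coarser. This happens fewer than $2s$ times, and the same holds for the second kind.
\end{proof}

The area formula, \eqref{qr} and Lemma \ref{l_val} give, for every compact $K\subset\cA$,
\begin{equation}\label{energy}
\limsup_{n\to\infty}\int_{\{\xi_n\in K\}}|D\Psi_n|^2\,dx<\infty\,.
\end{equation}

\subsection{Properness}

Fix a compact $K\subset\cA$, and take $\eps>0$ so small that the closed $4\eps$-neighborhood $K'$ of $K$ lies in $\cA$. Pass to a subsequence along which the measures $\mu_n=1_{\{\xi_n\in K'\}}|D\Psi_n|^2dx$ converge weakly to a finite measure $\mu$ on $\bO$, and the closures of the sets $\{\xi_n\in K\}$ have a Hausdorff limit $\Sigma\subset\bO$, possibly empty.

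\begin{Lemma}\label{l_key}
Every accumulation point $x_0$ of $\Sigma$ lies in $L$.
\end{Lemma}

\begin{proof}
Take $y\in\Sigma$ at a small distance $\rho>0$ from $x_0$. The annulus $A=\{\rho/4\le|x-x_0|\le4\rho\}$ then contains no vertex of $\Omega$, and $\mu(A)<\eps^2/10$. So $\mu_n(A)<\eps^2/10$ for large $n$. Choose $y_n\to y$ with $\xi_n(y_n)\in K$, put $a_n=\Psi_n(y_n)$, and define
$$
f_n=\min(|\Psi_n-a_n|,3\eps)\ \text{ in }\Omega\,,\qquad f_n=3\eps\ \text{ outside }\Omega\,.
$$
If $4|c|\rho\le\eps$, then in the disc $B(x_0,4\rho)$ the inequality $|\Psi_n-a_n|\le3\eps$ implies $\xi_n\in K'$. On a side labeled $v_i$ we have $\nabla h_n\cdot v_i=H(v_i)$, so $\xi_n\notin K'$ there for large $n$. Thus $f_n$ is Lipschitz on $A$ and $\int_A|\nabla f_n|^2<\eps^2/10$. By the Cauchy--Schwarz inequality there are two circles centered at $x_0$, with radii in $(\rho/4,\rho/2)$ and $(2\rho,4\rho)$, on each of which $f_n$ oscillates by less than $\eps$.

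Suppose that $f_n>\eps$ on both. Let $V$ be the component containing $y_n$ of the part of $\Omega$ between them. Then $|\Psi_n-a_n|>\eps$ on $\partial V$. By openness, $\Psi_n(V)$ contains $B(a_n,\eps)$, and so $\mu_n(A)\ge\pi\eps^2$. This is a contradiction.

Hence $f_n<2\eps$ on one of the circles. That circle lies in $\Omega$, and so does the disc it bounds, because $\rho$ is small. By the maximum principle, $|\Psi_n-a_n|<2\eps$ in the whole disc. Thus $\xi_n\in K'$ on $B(x_0,\rho/4)$ for all large $n$. By \eqref{qr} the $\xi_n$ are locally equicontinuous there. So $h$ is $C^1$ near $x_0$, with gradient in $\nabla\Ronk(K')\subset\Delta^*$.
\end{proof}

For $x\in\Omega$, let $D^+h(x)$ be the set of $q$ such that $h(x+\eta)\le h(x)+q\cdot\eta+o(|\eta|)$. Define $D^-h(x)$ by the opposite inequality. Both are subsets of $\Delta$.

\begin{Proposition}\label{p_reg}\
\begin{itemize}
\item[\textup{(a)}] The map $\nabla h:L\to\Delta^*$ is proper.
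\item[\textup{(b)}] If $x\in\Omega\setminus L$, then $D^\pm h(x)$ does not meet $\Delta^*$.
\item[\textup{(c)}] On a component $U$ of $\Omega\setminus\overline L$, either $h$ is affine with gaseous slope, or $D^-h(x)\subset\partial\Delta$ for all but finitely many $x$.
\end{itemize}
\end{Proposition}

\begin{proof}
If $q\in D^+h(x_0)$, there is a $C^1$ function $\varphi$ with $\nabla\varphi(x_0)=q$ such that $h-\varphi$ has a strict local maximum at $x_0$. Local maxima of $h_n-\varphi$ give points
\begin{equation}\label{touch}
y_n\to x_0\,,\qquad\nabla h_n(y_n)\to q\,.
\end{equation}
The same is true for $D^-h$. In particular, $x_0\in\Sigma$ if $q\in\Delta^*$ and $\nabla\sigma(q)$ is interior to $K$.

(a) Suppose that $y_j\in L$, $y_j\to x_0\notin L$ and $\nabla h(y_j)\to q\in\Delta^*$. Take for $K$ a closed disc centered at $\nabla\sigma(q)$. Then $y_j\in\Sigma$ for large $j$, contrary to Lemma \ref{l_key}.

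(b) Let $q\in D^+h(x_0)\cap\Delta^*$ with $x_0\notin L$, and take $K$ and $\varphi$ as above. For small $\eta$, the function $h-\varphi-\eta\cdot x$ has a local maximum at a point $x_\eta\in\Sigma$, and $x_\eta\to x_0$ as $\eta\to0$. By Lemma \ref{l_key}, $x_\eta=x_0$ for all small $\eta$. Hence $h(x)\le h(x_0)+q\cdot(x-x_0)-\alpha|x-x_0|$ near $x_0$, for some $\alpha>0$. This contradicts Lemma \ref{l_comp}, applied to $q\cdot x-M|x-x_0|^2$ with $M$ large, on a small disc.

(c) Draw a small circle around each gaseous slope, and let $K$ be a neighborhood of the images of these circles under $\nabla\sigma$. By Lemma \ref{l_key}, the compact set $\Sigma\setminus L$ is finite. So $U\setminus\Sigma$ is connected, and on each of its compact subsets $\nabla h_n$ avoids the circles for large $n$. Suppose that $D^-h$ contains a gaseous slope $p$ at some point of $U\setminus\Sigma$. By \eqref{touch} and connectedness, $\nabla h$ lies in the closed disc around $p$ almost everywhere in $U$. By (b) it equals $p$.
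\end{proof}

\section{Proof of Theorem \ref{t1}}

If $L$ is empty, parts (i)--(iii) hold with $d=0$ and $Q=1$. So we assume $L\neq\emptyset$ until Section \ref{s_fac}.

\subsection{Complex structure}\label{s_cx}

The facts in this subsection go back to \cite{KO}. We include the computation because the orientation matters. On $L$ put
$$
F=(\log\zeta,\log\omega)=\xi-cx+i\pi J\nabla h\,,\qquad S=\pi^{-1}D^2\sigma(\nabla h)\,.
$$
Since $\det S=1$, the matrix $I=SJ=JS^{-1}$ satisfies $I^2=-1$. It defines a complex structure on $L$ with the standard orientation. The matrix $B=D\xi-c/2$ is traceless and $S^{-1}B$ is symmetric, so $IB+BI=\tr(IB)=0$. Therefore
$$
DF=(B-c/2)+iI(B+c/2)=(B-c/2)(1-iI)\,.
$$
Thus $DF\,I=i\,DF$, that is, $F$ is holomorphic.

The function $\zeta$ is not constant on any component of $L$. Otherwise $\partial_2h$ would be constant there, so $\nabla h$ would be constant along vertical segments, contrary to properness.

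Let $c=0$ and let $g=(zP_z,wP_w)$, viewed as a row vector. Differentiating $P=0$ along the parametrization in (H2) gives $g(S+iJ)=0$, or $gI=ig$. Hence $dQ_0=x\cdot dg+g\,dx$ is of type $(1,0)$, and $Q_0$ is holomorphic. It also follows that $\Re g$ and $\Im g$ are linearly independent at smooth points of $P$ over $\cA$.

\subsection{The polynomial $Q$}

The problem is covariant under $SL(2,\Z)$, so we may assume that no $v_i$ lies on a coordinate axis. By (H3), each of $\big|\log|\zeta|\big|$ and $\big|\log|\omega|\big|$ is then bounded by an affine function of the other. Put $f=\omega$ if $c\ne0$ and $f=Q_0$ if $c=0$. For some $M$,
\begin{equation}\label{growth}
|f|\le M\big(|\zeta|+|\zeta|^{-1}\big)^M.
\end{equation}
We also have the following property.
\begin{itemize}
\item[$(*)$] If a sequence leaves every compact subset of $L$ while $\log|\zeta|$ stays bounded, then $\Im\zeta$, $\Im\omega$ and $\Im f$ tend to zero along it.
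\end{itemize}
Indeed, $\xi$ stays bounded. By properness its limit points lie on $\partial\cA$, so those of $\nabla h$ are integral.

We now continue the curve $(\zeta,f)$ across the real plane. This is an instance of Alexander's theorem \cite{Al}, and has a short direct proof. Let $\widehat L$ be the disjoint union of $L$ and its complex conjugate, with $\zeta$ and $f$ extended by conjugation. By $(*)$, the map $\zeta:\widehat L\to\C$ is proper over each open half-plane $\pm\Im\zeta>0$. By symmetry it has the same degree $D$ over both. Since it is open, real values have at most $D$ preimages, counted with multiplicity. The power sums
$$
s_k(a)=\sum_{\zeta(t)=a}f(t)^k
$$
are holomorphic on $\C\setminus\R$, and $s_k(\bar a)=\overline{s_k(a)}$.

Let $a\to a_0\in\R\setminus0$. Some preimages of $a$ converge to the preimages of $a_0$. These come in conjugate pairs, so their contribution has a real limit. The remaining preimages leave every compact set, and $(*)$ and \eqref{growth} apply to them. Hence $\Im s_k\to0$. By Schwarz reflection and \eqref{growth}, $s_k$ is a real Laurent polynomial. So is
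\begin{equation}\label{norm}
T(a,b)=\prod_{\zeta(t)=a}\big(b-f(t)\big)\,,
\end{equation}
and $T(\zeta,f)=0$ on $L$. For $c\ne0$ we take $Q=T$, up to a monomial factor.

\subsection{The liquid region is semialgebraic}

Let $Y$ be the set of $(x,z,w)$ such that $x\in\R^2$, $(z,w)$ is a point of $P$ over $\cA$, and $T(\zeta,f)=0$. Here $\zeta$ and $f$ are expressed through $x,z,w$ as before. In the coordinates of Theorem \ref{t1}(iii), $Y$ is semialgebraic.

Its dimension is at most two. For $c\ne0$, a point of $Q$ determines the arguments of $z$ and $w$, which by (H2) leaves finitely many choices for $(x,z,w)$. For $c=0$, a smooth point of $P$ leaves finitely many choices for $x\cdot g$, hence for $x$. Each of the finitely many singular points contributes at most a plane.

The graph $\Gamma$ of $(z,w)$ over $L$ is a surface, and by properness it is closed in $Y$. Triangulate $Y$. The intersection of $\Gamma$ with an open $2$-cell is closed in the cell, and is open by invariance of domain. So $\Gamma$ is the closure in $Y$ of a union of $2$-cells, and is semialgebraic. In particular, $L$ has finitely many components $L_j$, each finitely connected.

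\subsection{The double and the Newton polygon}

By Koebe's theorem, $L_j$ is conformally a domain bounded by finitely many circles and points. Since $\Im F$ is bounded, $F$ extends holomorphically over the points, and by \eqref{growth} so does $f$. We fill these points in. There is at least one circle, because $F$ is not constant. Let $X_j$ be the double of the resulting bordered surface, and let $X$ be the union of the $X_j$. Being the double of a planar surface, $X_j$ is an $M$-curve.

By $(*)$, all boundary values of $\zeta$ and $\omega$ lie in $\R\cup\infty$. So these functions extend by reflection to meromorphic functions on $X$. We call their zeros and poles \emph{ends}. All ends lie on the circles. By $(*)$, $f$ extends across the circles away from the ends, and by \eqref{growth} it is meromorphic at the ends too. By \eqref{norm}, the curve $T=0$ is the image of $X$ under $(\zeta,f)$, counted with multiplicity.

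Between the ends, $\nabla h=-\pi^{-1}J\,\Im F$ is constant and integral along the circles. At an end choose a local coordinate $t$ in which $L$ is $\{\Im t>0\}$. Then
$$
F=-\nu\log t+\text{holomorphic}\,,\qquad\nu\in\Z^2\setminus0\,.
$$
Since $\Re F-\xi$ is bounded, (H3) shows that $\nu=kv_i$ for some $i$ and some $k>0$, and that the limit values of $\nabla h$ at the end lie on $e_i$. As we pass the end with $L$ on the left, $\arg t$ decreases from $\pi$ to $0$. So $\nabla h$ moves by $-kJv_i$, which is $k$ lattice steps clockwise along $e_i$.

Thus along each circle $\nabla h$ is either constant or makes a whole number of clockwise turns around $\partial\Delta$. Let $d$ be the total number of turns. Then the proper map $\nabla h$ has degree $-d$. Every $X_j$ has an end, so there are at most $d$ components. This proves (i).

Further, the sum of the numbers $k$ over the ends with direction $v_i$ is $d$ times the lattice length of $e_i$. For the image of any compact curve in $(\C^*)^2$, this sum is the lattice length of the side of its Newton polygon with outer normal $v_i$. Hence the image of $X$ under $(\zeta,\omega)$ has Newton polygon $d\Delta$. For $c=0$ this image is a multiple of $P$, so $X\to P$ has degree $d$. This proves (ii).

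\subsection{Continuity at the frozen boundary}

Let $y=(y_1,y_2)\in\partial L$. The cluster set in $X$ of a local component of $L$ at $y$ is connected. So, to finish the proof of (iii), it suffices to show that the cluster set is finite. Let $t_0\in X_j$ be a cluster point which is not an end.

If $c=0$, then $t_0$ is a zero of the meromorphic function $Q_0-y\cdot g$. On $L$ this function equals $(x-y)\cdot g$, so it does not vanish identically on $X_j$.

If $c\ne0$, then $t_0$ is a zero of $P(z',w')$, where $(z',w')=(e^{cy_1}\zeta,e^{cy_2}\omega)$. Suppose that this function vanishes identically on $X_j$. Take a sequence in $L$ converging to $y$ in the plane and to $t_0$ in $X$. Along it, $(z,w)$ and $(z',w')$ are eventually nonreal points of $P$ with the same arguments. They converge to the same smooth real point of $P$.

Near that point, the sign in (H2) is determined by the sign of $\Im z$ or of $\Im w$, so it is the same for the two points. Their slopes $q,q'$ are then congruent modulo $2\Z^2$. By the continuity of $\nabla\Ronk$ they have the same limit, so eventually $q=q'$. Then $(z,w)=(z',w')$ and $x=y$, which is absurd.

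\subsection{Facets}\label{s_fac}

By (iii), the set $L$ and the map $\nabla h|_L$ are globally subanalytic. We use the standard finiteness properties of such objects, see \cite{vdD,vdDM}. The set $\Omega\setminus\overline L$ has finitely many components. The set $\partial L\cap\Omega$ consists of finitely many points and analytic arcs, and along the arcs $\nabla h$ has continuous one-sided limits $p$ from $L$. By properness, $p\in\partial\Delta\cup G$.

\begin{Lemma}\label{l_flux}
If $p(y)$ is a nonintegral point of $e_i$, then the arc through $y$ is tangent to $v_i$ at $y$.
\end{Lemma}

\begin{proof}
Suppose not. Slide a short piece of the arc into $L$ parallel to $v_i$, by distances from $\delta$ to a small fixed $\delta_0$. In the region swept out, $\nabla h$ is close to $p(y)$, so $\xi$ stays within bounded distance of $\R_{\ge0}v_i$. The flux of $\xi$ through the two straight sides therefore stays bounded as $\delta\to0$. On the side at distance $\delta$, the field $\xi$ tends to infinity uniformly, and so does its flux. This contradicts $\dv\xi=c$.
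\end{proof}

Let $U$ be a component of $\Omega\setminus\overline L$ of the second kind in Proposition \ref{p_reg}(c). Let $Z$ be a finite set containing the exceptional points of that statement, the vertices of $\Omega$, and the points of $\partial L\cap\Omega$ off the arcs. Put $V=U\setminus Z$. Only finitely many lines parallel to some $v_i$ meet $Z$ or are tangent to an arc. Take a point $x\in V$ off these lines at which $q=\nabla h(x)$ exists. We claim that $q$ is integral and that the tangent plane at $x$ belongs to a finite list.

Let $V_x$ be the open set of $y$ with $[x,y]\subset V$. If $\psi$ is smooth with gradient in $\Delta^\circ$, the function $y\mapsto h(y)+\psi(x-y)$ has no local minimum in $V_x$. Letting $\psi\to H$, we find $y\in\partial V_x$ with $h(y)+H(x-y)\le h(x)$. Since $h$ is admissible, equality holds, and it holds for every point of $[x,y]$ in place of $y$. After shortening the segment we have $[x,y)\subset V$, $y\in\partial V$, and
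\begin{equation}\label{null}
h(x)-h(y)=H(x-y)=q\cdot(x-y)\,.
\end{equation}
So the tangent plane at $x$ passes through $(y,h(y))$. If the translate of $[x,y]$ by a small $\eta$ stays in $\bO$, then
\begin{equation}\label{sub}
h(y+\eta)\ge h(x+\eta)-H(x-y)=h(y)+q\cdot\eta+o(|\eta|)\,.
\end{equation}
There are three cases.

If $y\in Z$, then $x-y$ is parallel to no $v_i$. By \eqref{null}, $q$ is a vertex of $\Delta$.

If $y$ lies inside a side labeled $v_i$, then $x-y$ is transversal to it. Taking $\eta$ along the side in \eqref{sub} gives $q\in e_i$. By \eqref{null}, $q$ is an endpoint of $e_i$.

Otherwise $y$ lies on an arc with $L$ on one side and $V$ on the other. By \eqref{sub}, $q-p(y)$ is a nonnegative multiple of the normal pointing into $V$. Hence $[p(y),q]\subset D^-h(y)$. By Proposition \ref{p_reg}(b), either $p(y)=q$, or this segment lies in a side $e_i$ and the arc is tangent to $v_i$. Suppose that $q$ is a nonintegral point of $e_j$. By \eqref{null}, $x-y$ is parallel to $v_j$, so by the choice of $x$ the arc is not tangent to $v_j$. Then $p(y)=q$, contrary to Lemma \ref{l_flux}.

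Thus $q$ is integral in all cases. Moreover, $y$ lies in $Z$ or is a critical point of $y\mapsto h(y)-q\cdot y$ on a side or an arc. The derivative of this function is globally subanalytic, so it has finitely many critical values. This proves the claim.

By continuity, the graph of $h$ over $U$ lies in a finite union of planes with integral slopes. The lines over which two of these planes meet cut $U$ into finitely many pieces, and $h$ is affine on each. This proves (iv) and completes the proof of Theorem \ref{t1}. \qed

\section{Proof of Theorem \ref{t2}}

We now know that $\nabla h$ is globally subanalytic on $\Omega$, off a set of dimension one. Integrals of globally subanalytic functions depending on parameters are definable in the o-minimal structure $\R_{\rm an,exp}$, see \cite{CLR,vdDM}. So $h$ is definable.

Fix a regular value $q\in\Delta^*$ of $\nabla h|_L$ and put $u=h-q\cdot x$. The gradient of $u$ is nonzero almost everywhere, and $u$ increases strictly along every oriented side. The level sets of $u$ in $\bO$ are therefore finite graphs meeting $\partial\Omega$ in finite sets. Let $\kappa(x)$ be the number of arcs of the level set that issue from $x$.

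\subsection{Tangent cones}

Let $x_0\in\bO\setminus L$. Since $h$ is definable and Lipschitz, the limit
$$
h_0(\eta)=\lim_{\rho\to0}\frac{h(x_0+\rho\eta)-h(x_0)}{\rho}
$$
exists locally uniformly on the tangent cone of $\Omega$ at $x_0$. Put $u_0=h_0-q\cdot\eta$.

\begin{Lemma}\label{l_cone}
The function $h_0$ is piecewise linear. Along each of its edges, the two adjacent slopes lie on a common side $e_i$, and the edge has direction $\pm v_i$. The function $u_0$ vanishes on exactly $\kappa(x_0)$ rays and changes sign across each of them.
\end{Lemma}

\begin{proof}
At an interior point $\eta\ne0$ of the cone, $D^\pm h_0(\eta)$ does not meet $\Delta^*$. Otherwise, as in \eqref{touch}, there would be points tending to $x_0$ at which $D^\pm h$ meets a fixed compact subset of $\Delta^*$. This is excluded by Proposition \ref{p_reg}(a,b).

The function $h_0$ is homogeneous and definable, so it is $C^2$ off finitely many rays. The angular derivative of $\nabla h_0$ is orthogonal to $\eta$. Where it is nonzero, it is also parallel to a side of $\Delta$. This allows only finitely many directions $\eta$, so the derivative vanishes and $h_0$ is piecewise linear. On an edge, the segment joining the two slopes lies in $D^+h_0$ or in $D^-h_0$, hence in a side $e_i$.

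It follows that $u_0>0$ on an edge with direction $v_i$ and $u_0<0$ on an edge with direction $-v_i$. Also $u_0\ne0$ on the boundary rays. So $u_0$ is linear and nonconstant near each ray on which it vanishes. Every level arc from $x_0$ is tangent to such a ray, and each ray is tangent to at least one arc.

Suppose that two consecutive arcs are tangent to the same ray, and let $s$ be the coordinate along the ray. Between the arcs $u-u(x_0)$ is $o(s)$ and, say, positive. Fix a small $\eps>0$. For small $\rho$, the function $u-u(x_0)-\eps(s-2\rho)^2/\rho$ has an interior maximum in the part of this region where $\rho<s<3\rho$. At that point $D^+h$ contains a slope within $2\eps$ of $q$. This again contradicts Proposition \ref{p_reg}(a,b).
\end{proof}

\subsection{A formula for the degree}

\begin{Proposition}\label{p_deg}
We have
$$
d=m-\chi(\Omega)-\sum_{x\in\Omega\setminus L}\Big(\frac{\kappa(x)}2-1\Big)-\sum_{x\in\partial\Omega}\Big\lfloor\frac{\kappa(x)}2\Big\rfloor\,.
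$$
All terms in the two sums are nonnegative, and finitely many are nonzero.
\end{Proposition}

\begin{proof}
This is a Morse--Rad\'o count, compare \cite{HMW}. Put $\iota=1-\kappa/2$ in $\Omega$ and $\iota=(1-\kappa)/2$ on $\partial\Omega$. Counting the vertices and edges of the graph $u^{-1}(t)$ gives
$$
\chi\big(u^{-1}(t)\big)-\tfrac12\chi\big(u^{-1}(t)\cap\partial\Omega\big)=\sum_{u(x)=t}\iota(x)\,.
$$
By definable triviality \cite{vdD}, for all but finitely many $t$ the level set is a $1$-manifold whose boundary is its intersection with $\partial\Omega$. Then $\iota$ vanishes on it. Integrating over $t$ with respect to the Euler characteristic, we obtain
$$
\sum_x\iota(x)=\chi(\bO)-\tfrac12\chi(\partial\Omega)=\chi(\Omega)\,.
$$

In $L$ only the critical points of $u$ contribute, each with the sign of $\det D^2h$. Their total is $-d$. At $x\in\Omega\setminus L$ the number $\kappa$ is even. It is not zero, for otherwise $q\in D^\pm h(x)$, contrary to Proposition \ref{p_reg}(b). On $\partial\Omega$ the number $\kappa$ is even at the $2m$ extremal vertices and odd elsewhere. So $\partial\Omega$ contributes $m-\sum\lfloor\kappa/2\rfloor$.
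\end{proof}

This gives the upper bound in Theorem \ref{t2}.

\subsection{Edges reach the boundary}

\begin{Lemma}\label{l_edge}
Suppose that $h_0$ has a concave edge with slopes on $e_i$ and direction $v_i$. Then $h(x_0+\tau v_i)=h(x_0)+\tau H(v_i)$ for $\tau>0$, until the ray meets $\partial\Omega$. For a convex edge with direction $-v_i$, the same holds with $\tau<0$.
\end{Lemma}

\begin{proof}
Consider the first case. Let $v=v_i/|v_i|$, and let $(s,t)$ be orthonormal coordinates centered at $x_0$, with $s$ along $v$. Choose a nonintegral $p\in e_i$ strictly between the two slopes, and put $g=h-h(x_0)-p\cdot(x-x_0)$. Then $g$ is nonincreasing in $s$, and $g(s,0)=o(s)$. By concavity there are $\theta,\alpha>0$ such that $g(s,\pm\theta s)\le-\alpha s$ for small $s$.

Take any $\ell$ such that the segment $0<s\le\ell$, $t=0$ lies in $\Omega$. For small $\rho$, the closure of
$$
V=\{0<s<\ell\,,\ |t|<\theta\min(s,\rho)\}
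$$
lies in $\Omega\cup\{x_0\}$, and $g\le-\alpha\min(s,\rho)$ on the lateral boundary of $V$.

For small $\lambda>0$, the function $v\cdot\nabla\sigma(p-\lambda v)$ has negative derivative, and it tends to $+\infty$ as $\lambda\to0$. So for large $M$ we can define $\psi$ on $[0,\ell]$ by
$$
\psi(0)=0\,,\qquad v\cdot\nabla\sigma\big(p-\psi'(s)v\big)=M+(c-1)s\,.
$$
Here $\psi'>0$, and $\psi'\to0$ uniformly as $M\to\infty$. The function $\varphi=h(x_0)+p\cdot(x-x_0)-\psi(s)$ satisfies $\dv\nabla\sigma(\nabla\varphi)=c-1$.

The difference $h-\varphi=g+\psi$ is positive on the axis near $x_0$. For large $M$ it is nonpositive on the lateral boundary. By Lemma \ref{l_comp}, it is positive somewhere on the end $s=\ell$. Letting $M\to\infty$, we find a point $(\ell,t)\in\overline V$ where $g\ge0$. If $t\ne0$, then decreasing $s$ leads to a lateral point other than $x_0$ where $g\ge0$, which is impossible. So $g(\ell,0)\ge0$, and by monotonicity $g$ vanishes on the whole segment.
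\end{proof}

\subsection{The lower bound}

Assume that there are no taut paths. Call a sector between two consecutive zero rays of $u_0$ \emph{narrow} if its angle is less than $\pi$. If $u_0>0$ on a narrow sector, it cannot be convex there. So it has a concave edge, whose direction is $+v_i$ because $u_0>0$. Likewise, a narrow sector with $u_0<0$ contains a convex edge with direction $-v_i$. In both cases Lemma \ref{l_edge} gives a segment from $x_0$ to $\partial\Omega$.

If $x_0\in\Omega\setminus L$ and $\kappa(x_0)\ge4$, there are narrow sectors of both signs. The two resulting segments form a taut path. Hence $\kappa=2$ on $\Omega\setminus L$.

If $x_0\in\partial\Omega$, a single narrow sector already gives a taut path. There is such a sector if $\kappa(x_0)\ge3$, and also if $\kappa(x_0)=2$ and the angle of $\Omega$ at $x_0$ is at most $\pi$. So $\lfloor\kappa/2\rfloor$ vanishes on $\partial\Omega$, except possibly at the $r$ nonconvex extremal vertices, where it is at most $1$. Now Proposition \ref{p_deg} gives $d\ge m-\chi(\Omega)-r$. \qed

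\subsection{Proof of Corollary \ref{c1}}

Let $C$ be cyclic, with each label occurring $N$ times. At a vertex, let $\theta\in(0,\pi)$ be the angle between the two labels. The boundary turns by $\pi-\theta$ if the vertex is extremal and by $-\theta$ otherwise. Thus $r=0$, and the total turning is $2\pi\chi(\Omega)=2\pi m-2\pi N$. By Theorem \ref{t2}, $d=N$.

Now let $\Omega$ be simply connected and $G=\emptyset$. A Jordan curve $\gamma\subset L$ bounds a domain $D\subset\Omega$. The difference between $h_n$ and a small translate of it satisfies the maximum principle in $D$, so the same is true for $h$. Hence on $L\cap D$ the gradient of $h$ lies in the convex hull of $\nabla h(\gamma)$, a compact subset of $\Delta^\circ=\Delta^*$. By properness, $L\cap\overline D$ is closed as well as open in $\overline D$, so $D\subset L$. Thus every $L_j$ is simply connected and every $X_j$ is a sphere. \qed

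\section{Examples}

\subsection{The fortress}

In \cite[Section 5.2]{KO}, both $\Delta$ and $\bO$ are the square $|x_1|+|x_2|\le1$, and the contour bounds the graph of $(1+x_2^2-x_1^2)/2$. The computation there starts from the expectation that $Q$ has the same Newton polygon as $P$. Inside $\Omega$ the function just written has gradient in $\Delta^\circ$, so there are no taut paths. Since $m=2$ and $r=0$, Theorem \ref{t2} gives $d=1$. This confirms the expectation for every $c\neq0$.

\subsection{A notched hexagon}

For lozenge tilings of the regular hexagon, $m=3$ and $d=2$. Remove from one corner a rhombus small enough to lie inside the facet. The liquid region does not change. The new contour describes plane partitions of bounded height over an L-shaped base, so it has no taut paths. It has $m=4$ and $r=1$, and therefore $d=m-\chi(\Omega)-r$. Thus the term $r$ in Theorem \ref{t2} cannot be dropped.

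\end{document}
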